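\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\NE}{NE}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Strict ergodicity in rank one]
{Strict ergodicity and nonergodic directions for translation surfaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which translation surfaces with an orbit closure of rank one satisfy strict ergodicity. This class contains all branched covers of lattice surfaces and all Prym eigenforms. Strict ergodicity fails exactly when some surface in the orbit closure has a direction with at least two minimal components. In that case the minimal nonergodic directions are uncountable, and they have Hausdorff dimension exactly $1/2$ provided the surface does not cover a torus. We obtain primitive surfaces that satisfy topological dichotomy and attain this dimension.
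\end{abstract}
\maketitle

\section{Introduction and Statement of Theorems}

A translation surface $X=(X,\omega)$ of genus at least $2$ carries an area preserving linear flow in each direction. The flow is minimal outside the countable set of directions of saddle connections. Veech \cite{Ve} proved that on a lattice surface every direction is completely periodic or uniquely ergodic.

Cheung, Hubert and Masur \cite{CHM1} separated this conclusion into two properties. A surface satisfies \emph{topological dichotomy} if the direction of each saddle connection is completely periodic, and \emph{strict ergodicity} if all its minimal directions are uniquely ergodic. Write $\NE(X)$ for the set of minimal directions in which area is not ergodic. They proved that $\NE(X)$ is uncountable when $X$ is a double cover of a lattice surface branched over a singularity and an aperiodic point, and deduced that the first property does not imply the second. In contrast, Smillie and Weiss \cite{SW2} showed that covers of a lattice surface with one branch point satisfy strict ergodicity. In genus $2$, only lattice surfaces do \cite{CM}.

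The Hausdorff dimension of $\NE(X)$ is at most $1/2$, by a theorem of Masur \cite{Ma}. The non uniquely ergodic directions have positive dimension for almost every surface \cite{MS}, and dimension $1/2$ for almost every surface in certain components of strata \cite{AC,ChM,We2}. For double covers of a torus the dimension is $0$ or $1/2$, according to a Diophantine condition \cite{CHM2,We1}. Recently Wei and Yang \cite{WY} obtained dimension $1/2$ for every non-lattice eigenform of nonsquare discriminant in $\HHH(1,1)$.

We begin with two consequences of our main result.

\begin{thm}\label{thm:primitive}
There are translation surfaces $X$ of genus $4$ that satisfy topological dichotomy, cover no translation surface of lower genus, and have $\dim_H\NE(X)=1/2$.
\end{thm}

These are Prym eigenforms, for which topological dichotomy is due to Lanneau and Nguyen \cite{LN}. For the next statement, a point of a lattice surface is \emph{aperiodic} if its orbit under the affine group is infinite.

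\begin{thm}\label{thm:covers}
Let $X\to S$ be a translation cover, of any degree, of a lattice surface of genus at least $2$. Suppose that exactly one branch point $p$ is aperiodic. Consider embedded arcs from $p$ to another branch point, with no branch point in their interior.
\begin{enumerate}
\item If the complement of every such arc has connected preimage, then $X$ satisfies strict ergodicity.
\item Otherwise $\NE(X)$ is uncountable, and $\dim_H\NE(X)=1/2$ if $S$ is non-arithmetic.
\end{enumerate}
In particular, the dimension is $1/2$ for all the double covers of non-arithmetic lattice surfaces considered in \cite{CHM1}. It is also $1/2$ for the unfolding of the $(\frac{2\pi}{5},\frac{3\pi}{10},\frac{3\pi}{10})$ triangle.
\end{thm}

All these surfaces have $\GL^+(2,\R)$ orbit closures of \emph{rank one}. By work of Wright \cite{Wr2}, this is equivalent to asking that, on every surface in the orbit closure, the direction of any cylinder be completely periodic. Lattice surfaces, eigenforms of genus $2$, Prym eigenforms, and arbitrary branched covers of these all have this property. Our main theorem settles the question of strict ergodicity for the whole class.

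\begin{thm}\label{thm:general}
Let $X$ be a translation surface whose orbit closure $\MMM$ has rank one. Exactly one of the following holds.
\begin{enumerate}
\item On every surface in $\MMM$, every direction is completely periodic or uniquely ergodic. In particular $X$ satisfies strict ergodicity.
\item Some surface in $\MMM$ has a direction with at least two minimal components, and $\NE(X)$ is uncountable.
\end{enumerate}
In the second case, if $X$ is not a branched cover of a torus, then
$$\dim_H\NE(X)=\frac12.$$
\end{thm}

There is no genericity or Diophantine hypothesis. Torus covers have to be excluded from the last assertion, by \cite{CHM2}. We do not treat higher rank. We expect strict ergodicity always to fail there, but our proof uses complete periodicity throughout.

As in \cite{MS,CM,CHM1}, we produce nonergodic directions from sequences of partitions that exchange a summable amount of area. The idea of improving a partition by twisting in a cylinder of irrational height comes from \cite{CHM1}. In general, however, several relative periods must be made small at once, and the twists in one direction need not control them. The main step, Proposition~\ref{prop:steer}, combines twists in six directions, each magnifying the effect of the previous one, and bounds the amount of twisting polynomially. Its algebraic part is related to the study of ratios of moduli in \cite{Mc1,LNW}. A comparison of three consecutive twists also appears in \cite{WY}. The proof of unique ergodicity adapts Masur's criterion \cite{Ma}, in the spirit of \cite{SW2,Mc3}.

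\section{Background}

The zeros of our differentials are labelled by a fixed set $\Sigma$, and $\C$ is identified with $\R^2$. Cylinders are maximal, and marked points count as singularities. Invariant measures are carried by the orbits that are defined for all time. We use freely the fact that every translation surface has cylinders in infinitely many directions.

\subsection{Orbit closures of rank one}
An orbit closure $\MMM$ is an immersed submanifold, given in period coordinates by linear equations \cite{EMM} with coefficients in a real number field \cite{Wr1}. For a function $u$ on $\Sigma$, let $\delta u$ be the relative cohomology class $\beta\mapsto u(\partial\beta)$. Rank one means that there is a vector space $R$ of real functions on $\Sigma$, of sum zero, such that at every $(Y,\omega)\in\MMM$
\begin{equation}\label{eq:tangent}
T\MMM=\{g[\omega]+\delta w:\ g\in M_2(\R),\ w\in R^2\}.
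\end{equation}
A deformation that changes $[\omega]$ by classes $\delta w$, $w\in R^2$, will be called a \emph{rel deformation}. It preserves $\MMM$ and area. We view $w=(w_x,w_y)$ as a map $\Sigma\to\R^2$ and write $|w|$ for its maximum norm. For $v\in\R^2$ and $e\in R$ we put
$$v\times w=v_xw_y-v_yw_x\in R,\qquad ev=(v_xe,v_ye)\in R^2.$$
From now on $\MMM$ is the orbit closure of a surface $X$ of area one, and has rank one.

\begin{thm}[Wright \cite{Wr2}, Mirzakhani--Wright {\cite[Theorem 1.4]{MW}}]\label{thm:cyl}
On each surface in $\MMM$, the direction of a cylinder is completely periodic. The ratios of circumferences of parallel cylinders lie in a finite set depending only on $\MMM$.
\end{thm}

It follows that there is $c_0>0$ such that nonparallel cylinders on a surface of area one in $\MMM$ have circumferences satisfying
\begin{equation}\label{eq:cc}
cc'\ge c_0^2.
\end{equation}
Indeed, the surface is a union of boundedly many cylinders of circumference $O(c)$. Each is crossed by a closed geodesic of length $O(c')$, and so has height $O(c')$.

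Call a sequence of area one surfaces in $\MMM$ \emph{tame} if the circumferences of all their cylinders are bounded away from $0$. By Theorem~\ref{thm:cyl} and \eqref{eq:cc}, it is enough that each term contain a cylinder of one fixed circumference.

\subsection{Limits of translation surfaces}
We use the partial compactification of \cite{MW}.

\begin{thm}[Mirzakhani--Wright \cite{MW}, Chen--Wright \cite{CW}]\label{thm:limit}
A sequence of area one surfaces in $\MMM$ has a subsequence $(Y_\nu,\omega_\nu)$ that converges to a possibly disconnected or empty translation surface $(Y_\infty,\omega_\infty)$ with marked points, in the following sense. There are embeddings $\iota_\nu$ into $Y_\nu$, defined outside shrinking discs about the marked points, whose derivatives tend uniformly to the identity. The injectivity radius of $Y_\nu\setminus\Sigma$ tends uniformly to $0$ off the image of $\iota_\nu$.

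Let $f_\nu$ be the associated collapse map from $Y_\nu$ to $Y_\infty$ with some marked points identified. Then $f_\nu^*[\omega_\infty]$ is tangent to $\MMM$ at $Y_\nu$ for large $\nu$.
\end{thm}

The last assertion is \cite[Theorem 1.2]{CW}, applied to the tangent vector that rescales $\omega_\infty$.

\subsection{Kronecker's theorem}
We need the following form of Khintchine's transference principle, and include a proof.

\begin{lemma}\label{lem:kron}
Let $L$ be a lattice in a Euclidean space $W$ of dimension $d$. There is a constant $C$ with the following property. Let $y,f\in W$ and $H,A\ge1$. Suppose that $\ell(f)=0$ for all $\ell$ in the dual lattice $L^*$ with $|\ell|\le H$ and $|\ell(y)|\le1/A$. Then there are $n\in L$ and $T\in[H,CAH^{d+1}]$ with $|Ty-n-f|\le C/H$.
\end{lemma}

\begin{proof}
Give $W^*$ the norm $\|\ell\|^2=H^{-2}|\ell|^2+A^2\ell(y)^2$, and identify $W$, with the dual norm, isometrically with $\R^d$. Fix a positive Schwartz function $\varphi$ on $\R^d$ whose Fourier transform is supported in the unit ball. By Poisson summation and the hypothesis,
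$$\sum_{n\in L}\varphi(n+f)=\sum_{n\in L}\varphi(n)=:s.$$
A unit ball contains at most $\#\{n:\|n\|\le2\}=O(s)$ points of $L+f$. Since $\varphi$ decays rapidly, $\|n+f\|\le C_d$ for some $n$, where $C_d$ depends only on $d$. Thus $n+f=Ty+z$ with $|T|\le C_dA$ and $|z|\le C_d/H$. By the pigeonhole principle there is a positive integer $j=O(H^d)$ such that $j(C_dA+H)y$ is within $1/H$ of $L$. Add $j(C_dA+H)$ to $T$.
\end{proof}

\section{Preliminary lemmas}

\subsection{Patchings}
The following notion replaces the slit construction.

\begin{definition}
A \emph{patching} of radius $r$ of $(Y,\omega)\in\MMM$ consists of a vector $w\in R^2$ with $|w|<r$ and disjoint compact connected subsurfaces $N_i$, the \emph{patches}, with branched coverings $\pi_i:N_i\to\{|z|\le r\}$. We require that each patch contain a zero, that each zero lie in a patch, and that
$$d\pi_i=\omega,\qquad \pi_i=w\ \text{ on }\Sigma\cap N_i.$$
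The \emph{core} $(Z,\omega_Z)$ is obtained by removing the patches and filling each boundary circle with a flat cone, whose apex is marked. We say that $\MMM$ \emph{splits} if some core is disconnected.
\end{definition}

The core has the same area as $Y$. Collapsing the patches lets us regard relative cohomology classes on $Z$ as classes on $Y$, and then
\begin{equation}\label{eq:periods}
[\omega]=[\omega_Z]+\delta w.
\end{equation}
The radius may be decreased to any number greater than $|w|$. If $w=0$ the patches are cones and $Z=Y$, so splitting implies $R\ne0$.

Let $w$ move in the ball $|w|<r$ of $R^2$, so that the set of pairs $p,q$ with $w(p)=w(q)$ does not change. Composing the $\pi_i$ with an isotopy of the disc that follows the points $w(p)$ gives a rel deformation of $Y$ with the same core. In particular we may \emph{shrink} the patching, replacing $w$ and $r$ by $sw$ and $sr$ for $0<s<1$. After shrinking, $gY$ has a patching with core $gZ$, for any given $g\in\GL^+(2,\R)$.

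If a core $Z$ has a cylinder, then all its components are completely periodic in that direction. Indeed, the cylinder persists as the patching shrinks. By Theorem~\ref{thm:cyl} all parallel regular leaves on the shrunk surfaces close up within a fixed length, and so the same is true on $Z$.

\begin{lemma}\label{lem:patch}
Let $Y_\nu\to Y_\infty$ be tame. Then $Y_\infty$ has area one. For some $r>0$ and all large $\nu$, the surface $Y_\nu$ has a patching of radius $r$, with vector $w_\nu\to0$, whose core has as many components as $Y_\infty$.
\end{lemma}

\begin{proof}
By tameness, a point of small injectivity radius is close to a zero. So the points omitted by $\iota_\nu$ lie within $o(1)$ of $\Sigma$. They form a set of area $o(1)$, whose components have diameter $o(1)$. This proves the first assertion.

Fix a small $r$. Remove from $Y_\nu$ the image of the complement of the $2r$-discs about the marked points, and let $N_i'$ be the components of what remains. Each contains a zero, and is mapped by $f_\nu$ into a contractible neighborhood of one marked point. By \eqref{eq:tangent} and Theorem~\ref{thm:limit},
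$$f_\nu^*[\omega_\infty]=g_\nu([\omega_\nu]-\delta w_\nu)$$
for some $w_\nu\in R^2$. Here we use that $g_\nu$ is invertible, because the absolute periods of $\omega_\infty$ span $\R^2$. Hence $\omega_\nu$ and $\delta w_\nu$ agree on all paths in $N_i'$ with endpoints in $\Sigma$. So $\omega_\nu$ has a primitive $\pi_i$ on $N_i'$ that equals $w_\nu$ at the zeros.

For zeros $p,q$ in the same $N_i'$ we have $w_\nu(p)-w_\nu(q)\to0$. After subtracting an element of $R^2$ that is constant on each $\Sigma\cap N_i'$, we may therefore assume $w_\nu\to0$. Then $\pi_i$ is $o(1)$ on the omitted set, and is close to the cone coordinate on the annuli that make up the rest of $N_i'$. Take $N_i=\{|\pi_i|\le r\}$.
\end{proof}

\begin{lemma}\label{lem:center}
If $\MMM$ splits, there is a patching with disconnected core such that no nonzero $u\in R$ is constant on the zeros of each patch.
\end{lemma}

\begin{proof}
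Take a patching with disconnected core $Z$, of area one, having the fewest patches. We may assume $Z$ is horizontally periodic. Suppose $u\ne0$ is constant on the zeros of each patch. Then $u$ defines a function on the marked points of $Z$. Since the patched surface is connected, this function is nonconstant on some component of $Z$.

Deform $Z$ by moving each marked point $q$ by $u(q)z$, where $z\in\R^2$. If $\delta u$ is nonzero on a horizontal saddle connection, move horizontally, with the appropriate sign, until the first such connection collapses. Otherwise a vertical motion changes the heights of the horizontal cylinders. It preserves area, so some cylinder is the first to collapse. Before moving vertically, move horizontally so that this cylinder contains a vertical saddle connection. In both cases two marked points with different values of $u$ approach each other. The areas of the components and the horizontal circumferences stay fixed.

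Glue sufficiently shrunk patches back in along this path. The result is a rel deformation of the original surface, and yields a tame sequence in $\MMM$. Its terms are divided, by curves within $o(1)$ of $\Sigma$, into parts whose areas are bounded below. Any limit has area one and is therefore disconnected. Lemma~\ref{lem:patch} now gives a patching with disconnected core in which the zeros of each old patch stay together and two old patches have merged. This contradicts minimality.
\end{proof}

\subsection{Cylinders near a disconnected core}
For the rest of this section, assume that $\MMM$ splits and fix a patching as in Lemma~\ref{lem:center}. Let $Z_1,Z_2,\dots$ be the components of its core $Z$. We may assume that $Z$ has area one and is horizontally and vertically periodic, and that the patches miss the middle curves of these cylinders.

Let $\CCC\subset R$ be a nonempty open convex cone such that every $u\in\CCC$ separates each pair of zeros that is separated by some element of $R$. Put
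$$\DDD=\{w\in R^2:\ -w_x\in\CCC,\ w_y\in\CCC\}.$$
Each condition $w(p)=w(q)$ holds either on all of $R^2$ or in codimension two. So, after a small rel deformation, we can move the vector of the patching into $\DDD$. Since $\DDD$ is convex, we obtain a continuous family of surfaces $X(w)\in\MMM$ with core $Z$, defined for all small $w\in\DDD$. Implied constants may depend on this family.

\begin{lemma}\label{lem:cyl}
The surface $X(w)$ decomposes into horizontal cylinders $C_j$, $j\in J$, whose combinatorics and circumferences $c_j$ do not depend on $w$. For $u\in R$, the class $\delta u$ vanishes on horizontal saddle connections. If $\delta_ju$ is its value on an arc crossing $C_j$ upward, then $C_j$ has height $h_j+\delta_jw_y$, where $h_j\ge0$ is constant. The $C_j$ with $h_j>0$ correspond bijectively to the horizontal cylinders of $Z$, which have circumferences $c_j$ and heights $h_j$.
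\end{lemma}

\begin{proof}
The horizontal middle curves of $Z$ persist in $X(w)$, so $X(w)$ is horizontally periodic. Each component of their complement contains a patch, hence a zero, so they lie in distinct cylinders. The class $[\operatorname{Im}\omega_Z]$ is dual to the sum of these curves weighted by the heights. With \eqref{eq:periods}, this gives the formula for the heights, and shows that $\delta w_y$ vanishes on each horizontal saddle connection. As $w_y\in\CCC$, so does every $\delta u$. These connections therefore keep their holonomy under small rel deformations, and the decomposition is locally constant in $w$.
\end{proof}

Call $C_j$ \emph{thick} if $h_j>0$, and \emph{thin} otherwise. Embed $R$ in $\R^J$ by $u\mapsto(\delta_ju/c_j)_j$, and set
$$m=(h_j/c_j)_j,\qquad W=\R m\oplus R,\qquad \alpha(t)=\sum_jc_j^2t_j\quad(t\in W).$$
The vector of moduli of $X(w)$ is $m+w_y$. Since the area is always one, $\alpha(m)=1$ and $\ker\alpha=R$.

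For $t\in\R^J$, let $X(w)^t$ be obtained by shearing each $C_j$ so that its top moves by $t_jc_j$. Up to isomorphisms preserving each cylinder, it depends only on $t$ modulo $\Z^J$. For $T\in\R$ and $e\in R$ we have
\begin{equation}\label{eq:shear}
\begin{pmatrix}1&T\\0&1\end{pmatrix}X(w)=X(w)^{T(m+w_y)},\qquad X(w_x+e,w_y)=X(w)^e,
\end{equation}
the latter when $(w_x+e,w_y)$ is a small element of $\DDD$.

\begin{lemma}\label{lem:rational}
The subspaces $W$ and $\R m$ of $\R^J$ are defined over $\Q$.
\end{lemma}

\begin{proof}
For $W$ we follow \cite{SW1,Wr2}. If $t\in W$, then $X(w)^t$ comes from $X(w)$ by a shear and a rel deformation, so it lies in $\MMM$. Since $\MMM$ is closed, the same holds for $t$ in the smallest rational subspace containing $W$. The derivative of the corresponding deformation is a real class in $T\MMM$ that vanishes on the core curves. By \eqref{eq:tangent} it has the form $s[\operatorname{Im}\omega]+\delta u$, so $t\in W$.

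If $u\in R$ and $\delta_ju=0$ for all thin $C_j$, then $u$ is constant on the zeros in each component of the complement of the middle curves. By the choice of patching, $u=0$. Thus $\R m$ is the subspace of $W$ on which the thin coordinates vanish.
\end{proof}

So the horizontal moduli of $Z$ are commensurable, and by symmetry so are the vertical ones. Applying a diagonal matrix, we may assume that $m$ belongs to the lattice $L=W\cap\Z^J$. Choose $\tau>0$ whose product with each vertical modulus of $Z$ is an integer.

On a component $Z_a$, let $D,D'$ be the diagonal matrices of horizontal and vertical moduli, and let $E$ be the intersection matrix of the two families of cylinders. As in the Thurston--Veech construction, the vector $c$ of horizontal circumferences satisfies
\begin{equation}\label{eq:PF}
E(\tau D')E^{\mathsf T}D\,c=\tau c.
\end{equation}
The matrix on the left is integral, nonnegative and irreducible. In particular $\tau$ is algebraic. The ratios $c_i/c_j$ are locally constant on $\MMM$, so they are algebraic too. Let $K\subset\R$ be the number field generated by these ratios and $\tau$. As $\alpha(m)=1$, we have $\alpha(L)\subset K$. There are three cases:
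\begin{enumerate}
\item[(I)] $\alpha(L)\not\subset\Q$;
\item[(II)] $\alpha(L)\subset\Q$ and $\tau\notin\Q$;
\item[(III)] $\alpha(L)\subset\Q$ and $\tau\in\Q$.
\end{enumerate}

\begin{lemma}\label{lem:arith}
In case {\rm(III)} there is $\lambda>0$ such that all $c_j$ lie in $\lambda\Q$ and all relative periods of $Z$ lie in $\lambda\Q^2$. Consequently $X$ covers a torus.
\end{lemma}

\begin{proof}
By \eqref{eq:PF} and the Perron--Frobenius theorem, the horizontal circumferences of $Z_a$ lie in $\lambda_a\Q$ for some $\lambda_a>0$. Since the moduli are rational, so do the heights, and then the vertical circumferences and widths. Thus the relative periods of $Z_a$ lie in $\lambda_a\Q^2$. We must show that the $\lambda_a$ are commensurable.

Let $\eta_a$ be the class on $X(w)$ given by $\operatorname{Re}\omega_Z$ on $Z_a$ and by $0$ on the other components. A horizontal saddle connection $\beta$ of $X(w)$, oriented to the right, collapses to a chain of such connections in $Z$. So the numbers $\eta_a(\beta)\in\lambda_a\Q$ are nonnegative and add up to its length. Let $\gamma_j$ be the core curve of $C_j$, and put $c_{ja}=\eta_a(\gamma_j)\ge0$. Then $c_j=\sum_ac_{ja}$, and only one term is nonzero if $C_j$ is thick.

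As $\alpha$ is rational, $\CCC$ contains a rational vector $t\in\Q^J$. The class $\delta t$ is zero in absolute cohomology, which means that $\sum t_jc_j\gamma_j=0$ in $H_1(X(w);\R)$. Let $\psi:\R\to\R$ be any $\Q$-linear map. Then also $\sum t_j\psi(c_j)\gamma_j=0$, and $\psi(c_j)=\sum_a\kappa_ac_{ja}$ with $\kappa_a=\psi(\lambda_a)/\lambda_a$. Evaluate $\sum\kappa_a^2\eta_a$ on the first relation and $\sum\kappa_a\eta_a$ on the second. Subtracting gives
$$\sum_jt_j\sum_{a<b}(\kappa_a-\kappa_b)^2c_{ja}c_{jb}=0.$$
Thick cylinders contribute nothing. For thin ones $t_j>0$, because heights are positive. Hence, for each $j$, the number $\kappa_a$ is the same for all $a$ with $c_{ja}>0$. Two cylinders that share a saddle connection have such an $a$ in common, and $X(w)$ is connected. So all $\kappa_a$ are equal. Since $\psi$ was arbitrary, the $\lambda_a$ are commensurable.

By \eqref{eq:periods}, the absolute periods of each $X(w)$ now form a lattice. The surfaces $gX(w)$ fill a set with nonempty interior in $\MMM$, so $X$ is one of them.
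\end{proof}

In case (I), choose an embedding $\sigma:K\to\C$ for which the conjugate functional $\alpha^\sigma$ differs from $\alpha$. Both equal $1$ at $m$, so $\alpha^\sigma$ is not identically zero on $R$. We replace $\CCC$ by a smaller cone on which $\alpha^\sigma$ has no zero.

\subsection{Twists and change of area}
Let
$$P=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad Q=\begin{pmatrix}1&0\\ \tau&1\end{pmatrix}.$$
Both $P^{-1}$ and $Q^{-1}$ map $\DDD$ into itself. We use six pairwise nonparallel vectors:
\begin{align*}
v_1&=(1,0), & v_4&=Pv_2=(1+\tau,\tau),\\
v_2&=Qv_1=(1,\tau), & v_5&=Pv_4=(1+2\tau,\tau),\\
v_3&=Qv_2=(1,2\tau), & v_6&=Qv_4=(1+\tau,2\tau+\tau^2).
\end{align*}
Let $U_{k,T}\in\SL(2,\R)$ be the shear $z\mapsto z+T(v_k\times z)v_k$.

\begin{definition}
Let $w\in R^2$ and $n\in L$. The \emph{twist} of $w$ by $n$ in direction $v_k$ is $w'=w+ev_k$, where
$$T=\alpha(n),\qquad e=T(m+v_k\times w)-n\in R.$$
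We call $T$ its \emph{time} and $e$ its \emph{displacement}.
\end{definition}

Let $\Omega(w)\subset X(w)$ be the copy of $Z_1$ with the discs of radius $2|w|$ about its marked points removed.

\begin{lemma}\label{lem:twist}
Let $w,w'$ be small elements of $\DDD$ related by a twist of time $T$ in direction $v_k$. There is an affine homeomorphism $X(w)\to X(w')$ with derivative $U_{k,T}$ that carries $\Omega(w)$ to $\Omega(w')$ up to a set of area $O(|w|+|w'|)$. Moreover, for every small $w\in\DDD$ and every $k$, the set $\Omega(w)$ agrees up to area $O(|w|)$ with a set invariant under the flow in direction $v_k$.
\end{lemma}

\begin{proof}
Up to area $O(|w|)$, the set $\Omega(w)$ is the union of the thick horizontal cylinders coming from $Z_1$. So for $k=1$ both statements follow from \eqref{eq:shear}. Taking $n=-m$ gives an affine map $X(w)\to X(P^{-1}w)$ with derivative $P^{-1}$ that respects $\Omega$ up to area $O(|w|)$. The same argument in the vertical direction gives such a map for $Q^{-1}$.

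Now write $v_k=gv_1$, where $g$ is a positive word in $P$ and $Q$. Since $v_1\times g^{-1}w=v_k\times w$, the vector $g^{-1}w'$ is the twist of $g^{-1}w$ by $n$ in direction $v_1$. Both statements follow by using the maps
$$X(w)\to X(g^{-1}w)\to X(g^{-1}w')\to X(w').\qedhere$$
\end{proof}

\subsection{Irrationality and prescribed displacements}

\begin{prop}\label{prop:steer}
Let $B\subset\DDD$ be compact. There are $\eps_0,b>0$ with the following property. Let $\eps<\eps_0$, let $w\in\eps B$ with $X(w)\in\SL(2,\R)X$, and let $e$ be a linear combination of $w_x,w_y$ with coefficients of modulus at most $1+1/\tau$. Order the six directions in any way. Then $w$ admits six successive twists in these directions, in this order, such that
\begin{itemize}
\item the first five displacements have norm at most $\eps^2$, and the last is within $\eps^2$ of $e$;
\item all the times are at least $1/\eps$;
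\item in cases {\rm(I)} and {\rm(II)}, all the times are at most $\eps^{-b}$.
\end{itemize}
\end{prop}

\begin{proof}
Put $y_k=m+v_k\times w$.

\emph{Step 1: combining the directions.} Suppose that we have subspaces $V_k\subset R$ and a number $M\ge1$ such that
\begin{enumerate}
\item[(A)] for all $f\in V_k$ and $H\ge1$ there is $n\in L$ with $T=\alpha(n)\ge H$ and $|Ty_k-n-f|\le1/H$;
\item[(B)] there are $f_k\in V_k$ with $|f_k|\le M$ and $|e-\sum f_k|\le\eps^3$.
\end{enumerate}
In this step only, renumber the directions in the given order. We choose the twists backward. Put $\mu_6=1$. For $k=6,\dots,1$, let $n_k,T_k$ be given by (A) with $f=\mu_kf_k$ and $H=M\eps^{-3}|\mu_k|^{-1}$, and for $k>1$ put
$$\mu_{k-1}=\frac{\mu_k}{T_k\,(v_k\times v_{k-1})}.$$
For small $\eps$ we have $|\mu_1|\le\dots\le|\mu_6|=1$ and $T_k\ge M\eps^{-3}$. Now perform the twists by $n_1,\dots,n_6$. Their displacements are
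$$e_k=(T_ky_k-n_k)+T_k\sum_{j<k}(v_k\times v_j)\,e_j.$$
We claim that
$$e_k=\mu_k\bigl(f_1+\dots+f_k+O(\eps^3)\bigr).$$
The first term of $e_k$ is $\mu_k(f_k+O(\eps^3))$. By induction, the term with $j=k-1$ is $\mu_k(f_1+\dots+f_{k-1}+O(\eps^3))$. The other terms are
$$O(T_k|\mu_{k-2}|M)=O(|\mu_k|M/T_{k-1})=O(|\mu_k|\eps^3).$$
This proves the claim. Hence $e_6=e+O(\eps^3)$, and $e_k=O(M/T_6)=O(\eps^3)$ for $k\le5$. The first two conclusions follow.

We shall take $V_k=E_k^\perp\cap R$ for suitable rational subspaces $E_k\subset W^*$, and obtain (A) from Lemma~\ref{lem:kron}. Applying $\alpha$ to the conclusion of that lemma gives $T-\alpha(n)=O(1/H)$, so its $T$ may be replaced by $\alpha(n)$. Write $V=\sum V_k$. The annihilator of $V_k$ is $E_k+\R\alpha$.

\emph{Step 2: case} (III). Let $E_k$ be spanned by the $\ell\in L^*$ with $\ell(y_k)=0$. Then (A) follows from Lemma~\ref{lem:kron}, with $A$ large in terms of $H$. For (B) we show that the rational subspace $V$ equals $R$.

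Let $\xi$ be a rational functional on $W$ vanishing on $V$ and $m$. Then $\xi\in E_k+\Q\alpha$, so $\xi(v_k\times w)=\xi(y_k)\in\Q$. Thus $\xi(w_x)$ and $\xi(w_y)$ are rational. By Lemma~\ref{lem:arith} there is a rational relative cycle $\beta$ with $\delta u(\beta)=\lambda\xi(u)$ for all $u\in R$, and \eqref{eq:periods} gives $\int_\beta\omega\in\lambda\Q^2$. Let $\Lambda\subset\lambda\Q^2$ be the lattice of absolute periods. After multiplying $\xi$ and $\beta$ by an integer, $\beta$ is integral and $\int_\beta\omega\in\Lambda$. That is, the divisor $\partial\beta$ has sum zero in the torus $\R^2/\Lambda$ covered by $X(w)$.

The surfaces that admit a torus covering of this degree, under which $\partial\beta$ has sum zero, form a closed invariant subset of the stratum. The orbit of $X(w)$ is dense in $\MMM$, so this subset contains all small rel deformations of $X(w)$. Hence $\delta u(\beta)=0$ for all $u\in R$, and $\xi=0$.

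\emph{Step 3: cases} (I) \emph{and} (II), \emph{choice of the subspaces.} If the proposition failed, there would be a sequence of data with $\eps\to0$ whose $\nu$th term is a counterexample for $b=\nu$. So it suffices to take any sequence of data with $\eps\to0$, and to find one $b$ that works along a subsequence. We suppress the index, pass to subsequences freely, and allow each assertion to fail for finitely many terms.

A sequence is \emph{moderate} if it is $O(\eps^{-a})$ for some $a$, and \emph{negligible} if it is $O(\eps^a)$ for every $a$. We write $\approx$ for equality up to a negligible error. A sequence in $K$ has \emph{moderate height} if its coordinates in a fixed $\Q$-basis have moderate numerators and denominators. This property is preserved by field operations, and so by the constructions of linear algebra, carried out in a fixed basis of $L$. A nonzero sequence of moderate height has an inverse of moderate height. Therefore
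\begin{equation}\label{eq:liouville}
\text{a sequence of moderate height with a negligible conjugate is zero.}
\end{equation}

For positive integers $a,b$ let
$$E_k(a,b)=\operatorname{span}\{\ell\in L^*:\ |\ell|\le\eps^{-a},\ |\ell(y_k)|\le\eps^b\}.$$
By a diagonal argument we may assume that each has eventually constant dimension. The minimum of this dimension over $b$ is bounded and nondecreasing in $a$. So for some $a_0$ it is constant on $a\ge a_0$, for each $k$. Choose $b_0$ attaining the minima for $a_0$, and put $E_k=E_k(a_0,b_0)$. For $a\ge a_0$ and $b\ge b_0$ we have $E_k\supset E_k(a_0,b)\subset E_k(a,b)$. Comparing dimensions,
\begin{equation}\label{eq:stable}
E_k(a,b)=E_k\quad\text{for each $a\ge a_0$ and each sufficiently large $b$.}
\end{equation}
By Lemma~\ref{lem:kron}, (A) holds for every moderate $H$, with moderate $T$. If (B) holds with moderate $M$, then Step 1 uses only moderate values of $H$ and produces moderate times. It remains to prove (B) in this form.

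\emph{Step 4: Galois conjugates.} By \eqref{eq:stable}, for each $b$ the space $E_k$ has a basis of integral vectors $\ell$ with $|\ell|\le\eps^{-a_0}$ and $|\ell(y_k)|\le\eps^b$. By Cramer's rule, a moderate element of $E_k\otimes\C$ has coefficients in these bases bounded by a power of $1/\eps$ independent of $b$. It is therefore negligible at $y_k$. In particular $\alpha\notin E_k$.

The spaces $V_k$ and $V$ have bases over $K$ of moderate height, and so does the annihilator of $V+\R m$. Let $\xi$ belong to such a basis of the annihilator. In case (II) the space $V$ is rational, and we take $\xi$ rational. Write
$$\xi=\xi_k+s_k\alpha,\qquad \xi_k\in E_k,\quad s_k\in K.$$
Both $\xi_k$ and $s_k$ have moderate height. Since $E_k$ is rational, the conjugates of $\xi_k$ lie in $E_k\otimes\C$. Since $m$ is rational, the conjugates of $\xi$ and $\alpha$ take the values $0$ and $1$ at $m$. Evaluating at $y_k$, we obtain for every embedding $\sigma:K\to\C$
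\begin{equation}\label{eq:galois}
\xi^\sigma(v_k\times w)\approx\sigma(s_k)\bigl(1+\alpha^\sigma(v_k\times w)\bigr).
\end{equation}
For the identity embedding this says $s_k\approx\xi(v_k\times w)$. By \eqref{eq:liouville}, the $s_k$ satisfy exactly each $K$-linear relation among the $v_k$. Thus $s_1,s_2,s_3$ and $s_2,s_4,s_5$ are arithmetic progressions, and
\begin{equation}\label{eq:relations}
s_4-s_2=\tau s_1,\qquad s_6=(2+\tau)s_2-s_1.
\end{equation}

In case (II) all $s_k$ are rational and $\tau$ is not. So \eqref{eq:relations} gives $s_1=0$, and then $s_2=0$.

In case (I) use the embedding $\sigma$ chosen after Lemma~\ref{lem:arith}, and take second differences of \eqref{eq:galois} along the two progressions. The left side is linear in $v_k$, while the right side is a product of two arithmetic progressions. The result is
$$\sigma(s_2-s_1)\,\alpha^\sigma(w_x)\approx0,\qquad \sigma(s_4-s_2)\,\alpha^\sigma(w_y)\approx0.$$
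As $w\in\eps B$, both $|\alpha^\sigma(w_x)|$ and $|\alpha^\sigma(w_y)|$ are at least a constant times $\eps$. By \eqref{eq:liouville}, $s_1=s_2=s_4$, and \eqref{eq:relations} again gives $s_1=s_2=0$.

In both cases $\xi(w_x)\approx0\approx\xi(w_y)$, so $\xi(e)\approx0$. This holds for a basis of moderate height of the annihilator, so $e$ is at negligible distance from $V+\R m$. Since $\alpha(e)=0$, it is at negligible distance from $V$. Expand the nearest point of $V$ in a basis extracted from the bases of the $V_k$. The coefficients are moderate, which gives (B) with moderate $M$.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

The two alternatives exclude each other. We show that the first holds if $\MMM$ does not split, and that the second holds if it does.

\subsection{Unique ergodicity}
Suppose $\MMM$ does not split. Let $Y\in\MMM$ have area one, and suppose its vertical direction is not completely periodic. Put $g_t=\operatorname{diag}(e^t,e^{-t})$. By \eqref{eq:cc}, the cylinders on $g_tY$ of circumference less than $c_0$ are parallel. If they existed for all large $t$, their direction on $Y$ would be locally constant in $t$, hence constant, hence vertical. This contradicts Theorem~\ref{thm:cyl}. So there is a tame sequence $Y_\nu=g_{t_\nu}Y\to Y_\infty$ with $t_\nu\to\infty$. By Lemma~\ref{lem:patch}, $Y_\infty$ is connected and has area one.

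Let $\varphi$ be continuous on $Y$, and let $\varphi_\nu$ be the corresponding function on $Y_\nu$. Pass to a subsequence along which $\varphi_\nu\circ\iota_\nu$ has a weak limit $\varphi_\infty$. The oscillation of $\varphi_\nu$ on horizontal segments of bounded length tends to $0$, so $\varphi_\infty$ is horizontally invariant. By the mean ergodic theorem, $\varphi$ is an $L^2$ limit of sums of a vertically invariant function and finitely many coboundaries $\chi\circ\phi_s-\chi$, where $\phi$ is the vertical flow. On $Y_\nu$ the map $\phi_s$ moves points by $se^{-t_\nu}$, so each coboundary tends weakly to $0$. Thus $\varphi_\infty$ is vertically invariant as well. It is therefore the constant $\int_Y\varphi$.

Let $x\in Y$ be a generic point of an ergodic invariant probability measure $\rho$. On $Y_\nu$, a vertical leaf leaves any patch within time $2r$. So the forward leaf of $x$ contains a segment of fixed length, reached in bounded time, that stays a definite distance from $\Sigma$. Along a subsequence these segments are sides of rectangles converging to a rectangle in $Y_\infty$. The average of $\varphi_\nu$ over the segment tends to $\int\varphi\,d\rho$, by genericity. It differs by $o(1)$ from the average over the rectangle, which tends to $\int_Y\varphi$. Hence $\rho$ is area.

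\subsection{Two minimal components}
Now suppose $\MMM$ splits. Choose $z$ in the open second quadrant, parallel to no nonzero absolute period of the surfaces $X(w)$. Let $w=uz$, with $u\in\CCC$ small. Then $X(w)$ has no cylinder in direction $z$. All branch values of the patches lie on the line $\R z$, so the patches are trivial covers over the two open half discs bounded by that line. Hence a leaf of $Z_1$ in direction $z$ that misses the marked points is also a leaf of $X(w)$. It is not dense, so this direction has at least two minimal components.

\subsection{A tree of twists}
The linear maps
$$\Phi_1(w)=w-\frac{w_y}{2\tau}\,v_2,\qquad \Phi_2(w)=w+\Bigl(\frac{w_y}{2\tau}-\frac{w_x}{2}\Bigr)v_1$$
satisfy $\Phi_1(\DDD)\subset\DDD$ and $\Phi_2\Phi_1(w)=w/2$. Fix $w_*\in\DDD$ and a compact neighborhood $B\subset\DDD$ of $\{w_*,\Phi_1w_*\}$, and let $i_0$ be large. The surfaces $gX(w)$ with $|2^{i_0}w-w_*|<2^{-i_0}$ form a set with nonempty interior in $\MMM$. Our conclusions are invariant under $\SL(2,\R)$, so we may assume $X=X(w)$ for one such $w$. This vector is the root of the tree, and has level $i_0$.

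Let $w$ be a vertex of level $i$, and put $\eps=2^{-i}$ and $d=\dim W$. Each child of $w$ is obtained by thirteen twists.

The first twist is in direction $v_3$ and provides the branching. Consider the points $3j\eps^{-1}(m+v_3\times w)$, $1\le j\le2^{i^2}$, in the torus $W/L$. Cover the torus by $O(\eps^{-2d})$ sets of diameter $\eps^2$. Take the set that receives the most values of $j$, and subtract the smallest of these values from the others. Each difference gives a multiple of $m+v_3\times w$ within $\eps^2$ of some $n\in L$. We obtain at least $2^{i^2-O(i)}$ twists with displacement $O(\eps^2)$. Their times lie between $1/\eps$ and $2^{i^2+O(i)}$, and differ pairwise by at least $1/\eps$.

After each of these twists, apply Proposition~\ref{prop:steer} twice. Use the order $1,3,4,5,6,2$ to approximate $\Phi_1$, and then the order $3,4,5,6,2,1$ to approximate $\Phi_2$. The resulting child, of level $i+1$, is $w/2+O(\eps^2)$. So $2^iw$ changes by $O(2^{-i})$ from one level to the next, and stays within $O(2^{-i_0})$ of $w_*$. For large $i_0$, the proposition is thus always applied in $\eps B$, and all intermediate vectors lie in $\DDD$ and have norm $O(\eps)$. Lemma~\ref{lem:twist} applies to every twist. In particular all the surfaces stay in $\SL(2,\R)X$, and the construction continues indefinitely. Consecutive twists always have different directions.

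\subsection{The limiting directions}
Choose disjoint closed arcs $I_k\subset\R\mathbb P^1$ with $[v_k]$ in the interior of $I_k$. In a suitable affine coordinate $\zeta$ on $\R\mathbb P^1\setminus[v_k]$, the map $U_{k,T}^{-1}$ is $\zeta\mapsto\zeta-T$. The other five arcs are bounded in this coordinate, and the angular metric is comparable to $|d\zeta|/(1+\zeta^2)$. So for large $T$, the map $U_{k,T}^{-1}$ sends those arcs into $I_k$, with derivative comparable to $T^{-2}$.

To a vertex reached by twists with derivatives $U_1,\dots,U_N$ associate the arc $U_1^{-1}\cdots U_N^{-1}I_3$. The arc of a child whose first twist has time $T$ lies in
$$U_1^{-1}\cdots U_N^{-1}\,U_{3,T}^{-1}I_1.$$
For a vertex of level $i$, the arcs $U_{3,T}^{-1}I_1$ lie in $I_3$ and are separated by gaps of length at least $2^{-2i^2-O(i)}$. Hence the arcs of the children are disjoint and lie in the arc of the parent. The lengths tend to $0$, so the arcs define a Cantor set $\Theta$.

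Let $\theta\in\Theta$, and let $w_i$ be the vertices on the corresponding branch. Pull $\Omega(w_i)$ back to a set $\Omega_i\subset X$ by the maps of Lemma~\ref{lem:twist}. The area of $\Omega_i\,\triangle\,\Omega_{i+1}$ is $O(2^{-i})$. So the $\Omega_i$ converge in measure to a set $\Omega$, whose area is that of $Z_1$ and lies strictly between $0$ and $1$. By the same lemma, $\Omega_i$ agrees up to area $O(2^{-i})$ with a set invariant in a direction $\theta_i$, the pullback of $[v_3]$. This direction lies in the arc of $w_i$, so $\theta_i\to\theta$. Passing to the limit, the derivative of the indicator function of $\Omega$ in direction $\theta$ vanishes as a distribution on $X\setminus\Sigma$. Thus $\Omega$ is invariant up to a null set, and $\theta$ is not ergodic. This is the mechanism of the Masur--Smillie criterion \cite{MS}. All but countably many $\theta\in\Theta$ are minimal, so $\NE(X)$ is uncountable.

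Finally, suppose $X$ does not cover a torus. By Lemma~\ref{lem:arith} we are in case (I) or (II). The product of the thirteen times used at level $i$ is then at most $2^{i^2+O(i)}$. So for some constant $C$, each arc of level $i$ contains at least $q_i=2^{i^2-Ci}$ arcs of the next level, separated by gaps of length at least
$$\Delta_i=\prod_{j=i_0}^{i}2^{-2j^2-Cj}.$$
The standard estimate for such Cantor sets \cite[Example 4.6]{Fa} gives
$$\dim_H\Theta\ge\liminf_{i\to\infty}\frac{\log(q_{i_0}\cdots q_{i-1})}{-\log(q_i\Delta_i)}=\frac12.$$
With Masur's upper bound \cite{Ma}, this shows $\dim_H\NE(X)=1/2$. \qed

\section{Proof of Theorems~\ref{thm:covers} and \ref{thm:primitive}}

\subsection{Covers and the triangle}
Let $X\to S$ be as in Theorem~\ref{thm:covers}. Let $F\subset S$ be a finite set, invariant under the affine group, that contains the zeros and the periodic branch points. In the stratum of $X$, the covers of surfaces $gS$ of the given degree, branched over $F$ and at most one further point, form a closed invariant set of complex dimension $3$. Also $X$ is not a lattice surface. Indeed, a finite index subgroup of its affine group descends to $S$ and permutes the branch points, whereas $p$ is aperiodic. Hence $\MMM$ has rank one and dimension $3$, and its rel deformations move $p$. The $\GL^+(2,\R)$ images of the covers obtained by dragging $p$ in $S\setminus F$ form an open dense subset of $\MMM$.

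Suppose the complement of some arc has disconnected preimage. We may assume that the interior of the arc misses $F$. Dragging $p$ along it toward the other endpoint gives a tame sequence with disconnected limit. So $\MMM$ splits, by Lemma~\ref{lem:patch}.

Conversely, suppose $\MMM$ splits, and take surfaces $X(w)$ in the open dense subset with $w\to0$. They form a tame sequence, so their bases stay in a compact part of the orbit of $S$. The patches of radius $2|w|$ project into disjoint small discs, and the complement of these discs has disconnected preimage. A disc containing at most one branch point lifts to a union of discs, whose removal does not affect connectedness. The points of $F$ stay apart. So one disc contains $p$ and exactly one other branch point, and the complement of this disc alone has disconnected preimage. Join the two points inside the disc and drag $p$ back. This gives an arc of the required kind.

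If $S$ is non-arithmetic, its absolute periods do not form a lattice \cite{GJ}, so neither do those of $X$. Statements (1) and (2) now follow from the proof of Theorem~\ref{thm:general}. The double covers of \cite{CHM1} are obtained by gluing two copies of $S$ along an embedded arc \cite[\S2.5]{CHM1}, so they fall under (2).

The triangle unfolds to a double cover of the double pentagon. By \cite[\S5]{CHM1}, its orbit closure has rank one and contains the double covers given by arbitrarily short slits centered at a regular Weierstrass point. These form a tame sequence converging to two copies of the double pentagon. So the orbit closure splits, and the dimension is $1/2$. \qed

\subsection{Primitive examples}
Let $(S,\eta)\in\HHH(2)$ be a non-arithmetic lattice surface, normalized to have periods in $k(i)$ for a real quadratic field $k$. Consider the odd rational function
$$G(z)=-\frac{z^5}{(z^2-1)^3},\qquad G'(z)=\frac{z^4(z^2+5)}{(z^2-1)^4}.$$
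Fix a small $r$. For small $s\in\C^*$, the map $sG$ makes $N=\{|sG|\le r\}\subset\C\cup\{\infty\}$ a branched cover of the disc of radius $r$. It has two boundary circles, around $\pm1$, each of degree $3$. Remove the $r$-disc about the zero from each of $(S,\eta)$ and $(S,-\eta)$, and glue the two surfaces to $N$, symmetrically under $z\mapsto-z$. We obtain a surface $(X_s,\omega)\in\HHH(4,1,1)$, of genus $4$. It has an involution $\jmath$ with $\jmath^*\omega=-\omega$ and two fixed points, so the quotient has genus $2$.

The map $\gamma\mapsto\gamma-\jmath\gamma$ identifies $H_1(S;\Z)$ with the anti-invariant homology of $X_s$, and doubles both periods and intersection numbers. The real multiplication on the Jacobian of $S$ thus gives a self-adjoint operator on this homology with $\omega$ as an eigenvector. Its eigenspaces in cohomology are the plane spanned by $\operatorname{Re}\omega,\operatorname{Im}\omega$ and the symplectic complement of that plane. It is therefore complex linear on the Prym variety, and $X_s$ is a Prym eigenform. The component $\MMM$ of the eigenform locus containing this family is an orbit closure of rank one and dimension $3$ \cite{Mc2,LN}. It splits, since $N$ is a patch with core two copies of $S$.

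A non-arithmetic orbit closure of rank one contains only finitely many closed orbits \cite[Theorem 1.1]{LNW}. A closed orbit has $R=0$, so by Lemma~\ref{lem:patch} it cannot contain $X_s$ for arbitrarily small $s$. Hence the orbit of $X_s$ is dense in $\MMM$ for all small $s$. The absolute periods of $X_s$ are those of $S$, so it covers no torus. Theorem~\ref{thm:general} gives $\dim_H\NE(X_s)=1/2$.

Now choose $s$ with $sG(i\sqrt5)\in k(i)$. Then all absolute and relative periods of $X_s$ lie in $k(i)$. Lanneau and Nguyen \cite{LN} proved that a Prym eigenform in $\HHH(4,1,1)$ with this property satisfies topological dichotomy.

It remains to exclude a translation covering onto a surface of genus $2$ or $3$. By the Riemann--Hurwitz formula, the target would have genus $2$ and the degree would be at most $3$. The cone angle $10\pi$ on $X_s$ would then be $1$, $2$ or $3$ times one of $2\pi$, $4\pi$, $6\pi$, which is impossible. \qed

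\end{document}
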